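\documentclass[a4paper,11pt]{article}
\usepackage[left=20mm,right=20mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,xcolor,framed}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\definecolor{shadecolor}{gray}{0.88}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\qc}{q_{\mathrm c}}
\newcommand{\Jc}{J_{\mathrm c}}
\newcommand{\bc}{\beta_{\mathrm c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\sd}{\mathbin{\vartriangle}}
\newcommand{\vno}{\varnothing}
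\newcommand{\Ex}[1]{\langle #1\rangle}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\DeclareMathOperator{\Tr}{Tr}

\title{Thermal exponents at the quantum critical point\\ of the transverse-field Ising model in dimensions $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The critical curve of the transverse-field Ising model on $\Z^d$ ends at a quantum critical point, where the temperature $T$ is zero and the field $q$ takes a value $\qc$. For $d\ge3$, the theory of quantum criticality predicts that the susceptibility at $\qc$ diverges as $T^{-(d-1)}$, that the correlation length diverges as $T^{-(d-1)/2}$, and that the critical temperature vanishes as $(\qc-q)^{1/(d-1)}$. We prove these laws for the nearest-neighbor spin-$\frac12$ model, up to constants for every $d\ge4$ and up to logarithmic factors for $d=3$. The main tool is an exact random-current identity that compares the temperatures $T$ and $T/2$ through a double cover of space-time.
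\end{abstract}

\tableofcontents

\section{Introduction and the main results}

\subsection{Introduction}

The Ising ferromagnet is the basic example of a system with a continuous phase transition. Above four dimensions, its susceptibility $\chi$ diverges as $(\bc-\beta)^{-1}$ when the inverse temperature $\beta$ increases to its critical value \cite{A82,AG}. This is the mean-field law, and it follows from differential inequalities and an infrared bound.

A transverse field $q$ adds quantum fluctuations, which destroy the order even at zero temperature once $q$ exceeds a threshold $\qc$. At temperature $T=1/\beta$, the quantum model is equivalent to a classical one on the cylinder $(\R/\beta\Z)\times\Z^d$. Bj\"ornberg and Grimmett \cite{BG} and Crawford and Ioffe \cite{CI} used this to prove that the transition is sharp. Bj\"ornberg \cite{B13} established an infrared bound, and deduced the mean-field law when the couplings vary at fixed $T\ge0$. Kamijima and Sakai \cite{KS} varied the temperature instead, and asked how quantum effects change the divergence of $\chi$. They showed that the law $(\bc-\beta)^{-1}$ survives when $d>4$ and $q$ is small. The approach to the \emph{quantum critical point} $(T,q)=(0,\qc)$ by cooling, where a different exponent is expected, was left open in \cite[Section~1.3]{B13}.

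The predictions for this regime go back to work on quantum paraelectrics in the 1970s \cite{Re,SBS}. They are now part of the general theory of quantum criticality of Hertz \cite{He}, Millis \cite{Mi} and Sachdev \cite{Sa}. For $d\ge3$, thermal fluctuations should add a \emph{thermal mass} of order $T^{d-1}$ to $1/\chi$, so that
\begin{equation}\label{eq:prediction}
\chi|_{q=\qc}\approx T^{-(d-1)},\qquad T_{\mathrm c}(q)\approx(\qc-q)^{1/(d-1)},
\end{equation}
with logarithmic corrections when $d=3$. The number $1/(d-1)$ is called the shift exponent. The three-dimensional law $1/\chi\approx T^2$ is used in experiments as a signature of quantum criticality \cite{PCC,Ro}. For $d>3$, \eqref{eq:prediction} contradicts naive scaling, according to which $1/T$ is the only length at $\qc$ and $\chi\approx T^{-2}$.

The thermal mass is hard to detect rigorously. It vanishes for the Gaussian model, so it cannot be bounded below by inequalities that this model also satisfies. For $d>3$ it is much smaller than $T^2$, the expected cost of cutting the cylinder open, so comparisons of boundary conditions are too crude. Finally, the spin-$\frac12$ model has no small parameter.

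In this paper we prove \eqref{eq:prediction}. The cylinder at temperature $T/2$ is a double cover of the one at temperature $T$. We show that the ratio of the two susceptibilities is exactly the mean of $e^{W(\C)}$, where $\C$ is a random-current cluster and $W(\C)$ is a difference of free energies. For $d\ge4$ we then prove that $W$ is monotone up to negligible errors, and that it grows by an amount of order $T^{d-1}$ per unit length of $\C$. For $d=3$ we compare magnetizations on the two cylinders instead.

The closest rigorous results concern classical models. Duminil-Copin and Tassion \cite{DT} proved that the critical points of periodic slabs converge as the thickness grows. Liu, Panis and Slade \cite{LPS} bounded the Ising two-point function of a torus by the periodized two-point function of $\Z^d$, and bounded the difference from above; see \cite[Section~6.3]{Wa} for general covers. Propositions~\ref{prp:cover} and~\ref{prp:upper} below are analogues of these bounds. Our main task is to bound the difference from \emph{below}. For the auxiliary estimates we adapt arguments of Aizenman and Graham \cite{AG}, Aizenman and Fern\'andez \cite{AF}, and Duminil-Copin and Panis \cite{DP} to continuous time.

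\subsection{Transverse-field Ising model}

For a finite box $\Lambda\subset\Z^d$ containing the origin $o$, let
\[
H_\Lambda=-J\sum_{\{x,y\}\subset\Lambda:\,\|x-y\|_1=1}S^{(3)}_xS^{(3)}_y-q\sum_{x\in\Lambda}S^{(1)}_x,
\qquad
S^{(1)}=\begin{bmatrix}0&1\\1&0\end{bmatrix},\quad
S^{(3)}=\begin{bmatrix}1&0\\0&-1\end{bmatrix},
\]
acting on $(\mathbb C^2)^{\otimes\Lambda}$, where $J\ge0$ and $q>0$. The two-point function is
\[
G_\beta(t,x)=\lim_{\Lambda\uparrow\Z^d}
\frac{\Tr[e^{-(\beta-|t|)H_\Lambda}S^{(3)}_oe^{-|t|H_\Lambda}S^{(3)}_x]}{\Tr[e^{-\beta H_\Lambda}]}
\qquad(|t|\le\beta),
\]
extended periodically in $t$. For $\beta=\infty$ we let $\beta\uparrow\infty$ before $\Lambda\uparrow\Z^d$. The susceptibility $\chi=\chi(\beta,J,q)$ and the correlation length $\xi=\xi(\beta,J,q)$ are defined by
\[
g(r)=\sum_{x:\,x_1=r}\int_{-\beta/2}^{\beta/2}G_\beta(t,x)\,\dd t,\qquad
\chi=\sum_{r\in\Z}g(r),\qquad
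\frac1\xi=-\lim_{r\uparrow\infty}\frac{\log g(r)}r .
\]
Thus $\chi$ is the linear response to a longitudinal field; it is $\beta$ times the susceptibility of \cite{KS}. For $J=1$ we set
\[
\qc(\beta)=\inf\{q:\chi(\beta,1,q)<\infty\},\qquad \qc=\qc(\infty),\qquad
\bc(q)=\inf\{\beta:\chi(\beta,1,q)=\infty\}.
\]
It is known that $0<\qc<\infty$, and that the spontaneous magnetization is positive for $q<\qc(\beta)$ \cite{BG}.

\subsection{Main results}

We write $T=1/\beta$ throughout. The notation $f\asymp f'$ means that $f/f'$ lies between two positive constants that depend only on $d$.

\begin{shaded}
\begin{theorem}[Quantum-critical behavior for $d\ge4$]\label{thm:main}
Let $d\ge4$. There is a $\beta_0<\infty$ such that, for all $\beta_0\le\beta<\infty$ and $q\in[\qc,2\qc]$,
\begin{equation}\label{eq:main1}
\chi(\beta,1,q)\asymp\frac1{q-\qc+T^{d-1}},\qquad
\xi(\beta,1,\qc)\asymp T^{-(d-1)/2},\qquad
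\qc-\qc(\beta)\asymp T^{d-1}.
\end{equation}
Moreover, as $q\uparrow\qc$,
\begin{equation}\label{eq:main2}
1/\bc(q)\asymp(\qc-q)^{1/(d-1)}.
\end{equation}
\end{theorem}

\begin{theorem}[Three dimensions]\label{thm:three}
Let $d=3$. Then \eqref{eq:main1} holds up to factors bounded by a fixed power of $\log\beta$, and \eqref{eq:main2} holds up to a fixed power of $|\log(\qc-q)|$. In particular,
\[
\chi(\beta,1,\qc)=T^{-2+o(1)},\qquad \xi(\beta,1,\qc)=T^{-1+o(1)},\qquad 1/\bc(q)=(\qc-q)^{1/2+o(1)}.
\]
\end{theorem}
\end{shaded}

\begin{remark}
We do not identify the amplitudes, our powers of the logarithm for $d=3$ are not optimal, and $d=2$ is not covered. We also do not prove that $\qc(\beta)$ is monotone in $\beta$, only that $\qc(\beta)\le\qc(2\beta)$. By \eqref{eq:main1}, however, for $d\ge4$ and $q$ slightly below $\qc$, the model is ordered at \emph{all} temperatures below a constant multiple of $1/\bc(q)$.
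\end{remark}

\subsection{Organization}

In Section~\ref{s:proof} we deduce the theorems from five propositions and a differential inequality. Section~\ref{s:rep} sets up the random-current representation and proves this inequality. Section~\ref{s:apriori} contains a priori bounds on the two-point function. In Section~\ref{s:cover} we compare the temperatures $T$ and $T/2$ and bound the thermal mass from above. The lower bound is proved in Section~\ref{s:lower} for $d\ge4$, and in Section~\ref{s:three} for $d=3$.

\section{Quantum-critical behavior of the susceptibility}\label{s:proof}

We have the scaling relation
\begin{equation}\label{eq:scaling}
\chi(\beta,J,q)=q^{-1}\chi(\beta q,J/q,1),\qquad \xi(\beta,J,q)=\xi(\beta q,J/q,1).
\end{equation}
Unless stated otherwise, we therefore set $q=1$, vary $J$, and write $\chi_\beta$ and $\xi_\beta$. Let $d\ge3$, $\beta\ge2$ and
\[
\Jc=1/\qc,\qquad\delta=\Jc-J,\qquad
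L=\begin{cases}1&(d\ge4),\\ \log(2+1/\delta)&(d=3).\end{cases}
\]
Constants $c,C\in(0,\infty)$ depend only on $d$, unless a subscript indicates otherwise.

\subsection{Known properties of the two-point function}

When $\chi_\beta<\infty$, let
\[
\check G_\beta(t,k)=\sum_xe^{ik\cdot x}G_\beta(t,x),\qquad
\hat G_\beta(\omega,k)=\int_{-\beta/2}^{\beta/2}e^{i\omega t}\check G_\beta(t,k)\,\dd t,\qquad
B_\beta=(G_\beta*G_\beta)(0,o),
\]
where $k\in[-\pi,\pi]^d$, $\omega\in2\pi T\Z$ (or $\R$ if $\beta=\infty$), and $*$ is space-time convolution. The measure $\dd k$ has total mass one. We use the inequalities of Griffiths, Ginibre, Lebowitz, GHS and FKG freely, together with the following facts.

\begin{enumerate}[(i)]
\item $G_\beta$ increases in $J$ and decreases in $q$. If $\chi_\beta<\infty$, it decays exponentially in $x$, and also in $t$ when $\beta=\infty$ \cite{BG,CI}.
\item By the Lebowitz inequality, and by \cite[Theorem~1.3]{B13} at $\beta=\infty$ combined with \eqref{eq:scaling},
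\begin{equation}\label{eq:gamma}
\frac1{\chi_\beta(J)}\le\frac1{\chi_\beta(J')}+2d(J'-J)\quad(J<J'),\qquad
\frac1{2d\delta}\le\chi_\infty\le\frac{CL}\delta\quad(\delta>0).
\end{equation}
\item By the infrared bound \cite[Theorem~1.2]{B13} and $\hat G_\beta\le\chi_\beta$, uniformly for $J\le3\Jc$ and $e^{-2}\le q\le1$,
\begin{equation}\label{eq:IR}
0\le\hat G_\beta(\omega,k)\le\frac C{\omega^2+|k|^2+1/\chi_\beta}.
\end{equation}
\item By the spectral theorem, $\check G_\beta(t,k)$ is nonnegative and nonincreasing in $t\in[0,\beta/2]$. For $\beta=\infty$ it is the Laplace transform of a positive measure. By reflection positivity, $g(r)$ is log-convex in $r\ge0$. By the Messager--Miracle-Sol\'e inequalities, $G_\beta(0,x)\ge G_\beta(0,re_1)$ if $\|x\|_1\le r$. The last two facts are reviewed in \cite[Section~5]{ADC}. They use only spatial reflections, so they pass to the quantum model through the approximation of Section~\ref{ss:graph}.
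\end{enumerate}

We record some consequences. By (iv), $G_\beta(t,x)\le G_\beta(t,o)$, and the latter is nonincreasing on $[0,\beta/2]$. For $0<t\le\beta/2$, monotonicity in $t$ and summation of \eqref{eq:IR} over $\omega\ne0$ give
\begin{equation}\label{eq:mixed}
\check G_\beta(t,k)\le\frac{\hat G_\beta(0,k)}{2t},\qquad
\check G_\beta(t,k)\le\check G_\beta(0,k)\le T\hat G_\beta(0,k)+\frac C{|k|}.
\end{equation}
Every time is at distance at least $t/2$ from $0$ or from $t$, and hence
\begin{equation}\label{eq:conv}
(G_\beta*G_\beta)(t,x)\le2\int\hat G_\beta(0,k)\,\check G_\beta(t/2,k)\,\dd k .
\end{equation}
Log-convexity gives $g(r+s)\le g(r)e^{-s/\xi_\beta}$ for integers $r,s\ge0$, so that
\begin{equation}\label{eq:tail}
\sum_{|r|\ge s}g(r)\le2\chi_\beta e^{-s/\xi_\beta},\qquad
\hat G_\beta(0,k)\ge\frac{\chi_\beta}2\quad\text{for }|k|\le\frac c{1+\xi_\beta}.
\end{equation}
Finally, \eqref{eq:IR} and Parseval's identity give
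\begin{equation}\label{eq:bubble}
B_\beta\le C\times\begin{cases}1+T\log(2+\chi_\beta)&(d\ge4),\\ \log(2+\beta\wedge\chi_\beta)+T\chi_\beta^{1/2}&(d=3).\end{cases}
\end{equation}

\subsection{Proof of the main theorems}\label{ss:mainproof}

The first two propositions provide a priori information.

\begin{shaded}
\begin{proposition}\label{prp:cover}
We have $\chi_\beta\le\chi_{2\beta}$, $\chi_{2^n\beta}\uparrow\chi_\infty$, and $G_\beta(t,x)\le\sum_{n\in\Z}G_\infty(t+n\beta,x)$.
\end{proposition}

\begin{proposition}\label{prp:apriori}
If $\delta>0$, then $G_\infty(t,o)\le CL^3|t|^{1-d}$. If $2\le\beta\le\infty$, $\delta\ge0$ and $\chi_\beta<\infty$, then
\begin{equation}\label{eq:xi}
\xi_\beta^2\le1+C\chi_\beta\sum_{s\ge1}\big(s^{2-d}+Ts^{3-d}\big)e^{-(s-1)/\xi_\beta}.
\end{equation}
\end{proposition}
\end{shaded}

Together with \eqref{eq:gamma}, they imply that, for $\delta>0$,
\begin{equation}\label{eq:eps}
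\xi_\beta^2\le\xi_\infty^2\le CL^2/\delta,\qquad
\eps:=G_{2\beta}(\beta/2,o)\le CL^3T^{d-1}.
\end{equation}
The next three propositions measure the thermal mass.

\begin{shaded}
\begin{proposition}\label{prp:upper}
If $0<\delta\le\Jc/2$, then $\chi_{2\beta}-\chi_\beta\le C\eps\chi_{2\beta}^2$.
\end{proposition}

\begin{proposition}\label{prp:lower}
Let $d\ge4$. For all sufficiently large $\beta$ and all $\delta\in[T^d,T^{d-1}]$,
\[
\chi_{2\beta}\ge\chi_\beta\exp\big(cT^{d-1}\chi_\beta\big).
\]
\end{proposition}

\begin{proposition}\label{prp:three}
Let $d=3$ and $0<\delta\le c$. If $\chi_\beta\ge1/(7\delta)$, then $\delta\ge cT^2L^{-26}$.
\end{proposition}
\end{shaded}

To locate the ordered phase we use a variant of the differential inequalities in \cite{AG,B13}.

\begin{shaded}
\begin{lemma}\label{lem:diff}
Let $X(s)=1/\chi(\beta,\Jc e^s,e^{-2s})$, and let $B(s)$ be the bubble $B_\beta$ at the same parameters. If $0\le s_1<s_2\le1$ and $X(s_2)>0$, then
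$X(s_2)-X(s_1)\le\int_{s_1}^{s_2}\big(X(s)-1/B(s)\big)\,\dd s$.
\end{lemma}
\end{shaded}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:three}]
Let $\beta$ be large. Put $\LL=1$ for $d\ge4$ and $\LL=\log\beta$ for $d=3$.

\emph{Step 1: lower bound on $\chi$.} Summing Proposition~\ref{prp:upper} over $\beta,2\beta,4\beta,\dots$ gives
$\chi_\infty-\chi_\beta\le CL^3T^{d-1}\chi_\infty^2$.
By \eqref{eq:gamma}, it follows that $\chi_\beta\ge\chi_\infty/2\ge1/(4d\delta)$ once $\delta\ge C\LL^4T^{d-1}$. By monotonicity in $J$,
\begin{equation}\label{eq:chilower}
\chi_\beta\ge\frac c{\delta+\LL^4T^{d-1}}\qquad(0\le\delta\le\Jc/2).
\end{equation}
This step does not use Propositions~\ref{prp:lower} and~\ref{prp:three}.

\emph{Step 2: upper bound on $\chi$.} Let $\delta=\alpha\LL^{-27}T^{d-1}$ with a small constant $\alpha>0$, and suppose that $\chi_\beta\ge1/((2d+1)\delta)$. For $d=3$ this contradicts Proposition~\ref{prp:three}. For $d\ge4$, \eqref{eq:gamma} and Proposition~\ref{prp:lower} give
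\[
C\ge\chi_\infty/\chi_\beta\ge\chi_{2\beta}/\chi_\beta\ge e^{c/\alpha},
\]
which is false for small $\alpha$. Hence $1/\chi_\beta(\Jc-\delta)>(2d+1)\delta$, and \eqref{eq:gamma} yields
\begin{equation}\label{eq:chiupper}
1/\chi_\beta(\Jc)\ge\alpha\LL^{-27}T^{d-1}.
\end{equation}
Since $\chi_\beta(J)\le\chi_\beta(\Jc)\wedge\chi_\infty(J)$ for $J\le\Jc$, the claims about $\chi$ follow by \eqref{eq:scaling}.

\emph{Step 3: correlation length.} Let $J=\Jc$. By \eqref{eq:IR} and \eqref{eq:tail}, $\chi_\beta\le C(1+\xi_\beta)^2$. For $d\ge4$, \eqref{eq:xi} gives $\xi_\beta^2\le C\chi_\beta(1+T\log\xi_\beta)$. This forces $\log\xi_\beta\le C\log\beta$, and then $\xi_\beta^2\le C\chi_\beta$. For $d=3$ it gives $\xi_\beta^2\le C\chi_\beta(\log\xi_\beta+T\xi_\beta)$, so that $\xi_\beta\le\beta\LL^C$.

\emph{Step 4: phase boundary.} By \eqref{eq:gamma} and \eqref{eq:chiupper}, $\chi_\beta(J)<\infty$ for $J\le\Jc+c\LL^{-27}T^{d-1}$.

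For the converse we use Lemma~\ref{lem:diff}. By \eqref{eq:bubble}, $B(s)\le\bar B(X(s))$, where $\bar B(X)=C(1+T\log(2+1/X))$ for $d\ge4$ and $\bar B(X)=C(\LL+TX^{-1/2})$ for $d=3$. The function $X$ is nonincreasing, and $X(0)\le C\LL^4T^{d-1}$ by \eqref{eq:chilower}. Hence $X\bar B(X)\le\frac12$, and $\bar B(X)X'\le-\frac12$ almost everywhere on $\{X>0\}$. Therefore $X(s)>0$ implies
\[
s\le2\int_0^{X(0)}\bar B(X)\,\dd X\le C\LL^5T^{d-1}.
\]
Take $s=C'\LL^5T^{d-1}$ with $C'$ large, and apply this with $\beta e^{2s}$ in place of $\beta$. By \eqref{eq:scaling}, $\chi_\beta(\Jc e^{3s})=\infty$. This proves the claims about $\qc(\beta)$.

Finally, $\qc(\beta)\le\qc(2\beta)$ for all $\beta>0$, because the proof of Proposition~\ref{prp:cover} does not use $\beta\ge2$. Thus $\qc-\qc(\beta)\ge c$ for all $\beta\le\beta_0$, and the claims about $\bc(q)$ follow by inverting the bounds on $\qc(\beta)$.
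\end{proof}

\section{Random currents and the source switching}\label{s:rep}

\subsection{The space-time graph}\label{ss:graph}

Let $a=\beta/N$ with $N$ large, and let $\GG$ be the graph on $(a\Z/\beta\Z)\times\Lambda$. Its spatial edges carry the coupling $K_e=aJ$, and its temporal edges carry the coupling $K_e=K$ given by $e^{-2K}=aq$. By the Lie--Trotter formula, the correlations of the classical Ising model on $\GG$ converge to those of the quantum model as $a\downarrow0$. A longitudinal field $h\ge0$ is represented by edges of coupling $ah$ to a ghost vertex $\gh$; we take $h=0$ unless $h$ is mentioned. From now on $x,y,\dots$ denote space-time vertices, and $\int\dd x$ means $a\sum_x$.

Except in Section~\ref{s:apriori} and in the proof of Proposition~\ref{prp:cover}, $\Lambda$ is a torus. If $\chi_\beta<\infty$, the Simon--Lieb inequality shows in the usual way that the torus two-point function decays exponentially, uniformly in $\Lambda$, and converges to $G_\beta$. Susceptibilities and convolutions then converge too. We prove inequalities on $\GG$ with constants independent of $a$ and $\Lambda$, and let first $a\downarrow0$ and then $\Lambda\uparrow\Z^d$. Quantities on $\GG$ are denoted by the same symbols as their limits.

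Let $\tau_e=\tanh K_e$. Our estimates are uniform in $a$ for two reasons. First, both kinds of edges satisfy
\begin{equation}\label{eq:tau}
\tau_e(1-\tau_e^2)\le Ca .
\end{equation}
Second, suppose that $J\ge\Jc/2$, and that $y,z$ are neighbors or lie on the same time line at distance at most $\ell$. Then $G(y,z)\ge c_\ell$, so the Griffiths inequality gives
\begin{equation}\label{eq:harnack}
G(x,y)\le C_\ell\,G(x,z).
\end{equation}

\subsection{Source switching}

Let $\HH$ be any finite graph with couplings $K_e\ge0$. Let $Z_\HH$ be the average of $\exp(\sum_eK_e\sigma_e)$ over all spin configurations, where $\sigma_{uv}=\sigma_u\sigma_v$, and let $G_\HH$ be the two-point function. For a set $A$ of edges or vertices, $\HH\sm A$ is obtained by deleting these edges, or all edges that touch these vertices. By convention, $G_{\HH\sm A}(x,y)=0$ if $x$ or $y$ belongs to $A$. The Griffiths inequality implies
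\begin{equation}\label{eq:super}
Z_{\HH\sm A}\,Z_{\HH\sm A'}\le Z_\HH\,Z_{\HH\sm(A\cup A')}.
\end{equation}
For a single edge $e$ and an observable $O$, with $\Ex{\,\cdot\,;\,\cdot\,}$ denoting covariance,
\begin{equation}\label{eq:edge}
\frac{Z_\HH}{Z_{\HH\sm e}}=\cosh K_e\,\big(1+\tau_e\Ex{\sigma_e}_{\HH\sm e}\big),\qquad
\Ex O_\HH-\Ex O_{\HH\sm e}=\frac{\tau_e\Ex{O;\sigma_e}_{\HH\sm e}}{1+\tau_e\Ex{\sigma_e}_{\HH\sm e}}.
\end{equation}

A current $n$ assigns a nonnegative integer to each edge and has weight $\prod_eK_e^{n_e}/n_e!$. Its sources $\partial n$ are the vertices of odd degree. Let $\mu^{A,A'}_\HH$ be $Z_\HH^{-2}$ times the product weight on pairs of currents with $\partial n_1=A$ and $\partial n_2=A'$. Its total mass is $\Ex{\sigma_A}\Ex{\sigma_{A'}}$. An edge is open if $n_1+n_2>0$ on it. Write $x\sd y$ for $\{x\}\sd\{y\}$. The source switching \cite{GHS,A82} states that, for any function $F$ of $n_1+n_2$,
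\[
\mu^{A,A'}\big[F\,\ind{x\leftrightarrow y}\big]=\mu^{A\sd x\sd y,\,A'\sd x\sd y}\big[F\,\ind{x\leftrightarrow y}\big].
\]
It remains true when $n_2$ lives on a subgraph, provided the connection is required in that subgraph.

The cluster $\C(x)$ is the open component of $x$ together with the two currents on it. We use the same symbol for its vertex set. Its weight is
\begin{equation}\label{eq:weight}
w^{xy}_\HH(\C):=\mu_\HH^{x\sd y,\vno}[\C(x)=\C]=\iota(\C)\,\big(Z_{\HH\sm\C}/Z_\HH\big)^2,
\end{equation}
where $\iota(\C)$ is the weight of the currents on $\C$. These weights sum to $G_\HH(x,y)$. By \eqref{eq:super}, \emph{deleting edges that $\C$ does not use can only increase its weight.} Define
\[
Q_\HH(x,v;u,w)=\sum_\C w_\HH^{xv}(\C)\,G_{\HH\sm\C}(u,w)
=\mu_\HH^{x\sd v\sd u\sd w,\vno}[x\leftrightarrow v,\ u\leftrightarrow w,\ x\not\leftrightarrow u].
\]
Switching gives
\begin{equation}\label{eq:Q}
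\Ex{\sigma_x\sigma_u;\sigma_v\sigma_w}_\HH=Q_\HH(x,v;u,w)+Q_\HH(x,w;u,v).
\end{equation}
The following estimates are standard in spirit; for (b) see \cite[Appendix~A]{ADC}.

\begin{shaded}
\begin{lemma}\label{lem:conn}
Write $\mu=\mu_\HH^{x\sd y,\vno}$, $\C=\C(x)$, $G=G_\HH$ and $S(v,w)=G(x,v)G(w,y)+G(x,w)G(v,y)$.
\begin{enumerate}[(a)]
\item $\mu[v\in\C]=G(x,v)G(v,y)$.
\item $\mu[v,w\in\C]\le G(v,w)S(v,w)$.
\item If $\mathcal A$ is increasing in the set of open edges and $F$ is a set of edges, then $\mu[\mathcal A,\,F\text{ open}]\ge\mu[\mathcal A]\prod_{e\in F}\tau_e^2$. In particular, $\mu[\mathcal A,\,e\text{ closed}]\le(1-\tau_e^2)\mu[\mathcal A]$.
\item $\mu[v\in\C,\ vw\text{ open}]\le2K_{vw}S(v,w)$.
\end{enumerate}
\end{lemma}
\end{shaded}

\begin{proof}
Part (a) is the source switching. For (b), let $Y=G_{\HH\sm\C}(v,w)$. Inclusion--exclusion over the events $x\leftrightarrow y$, $x\leftrightarrow v$ and $x\leftrightarrow w$ under $\mu^{x\sd y\sd v\sd w,\vno}$ gives
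\[
\Ex{\sigma_x\sigma_y\sigma_v\sigma_w}=S(v,w)-G(x,y)G(v,w)+2\mu[Y].
\]
Also $\mu[v\leftrightarrow w]=G(v,w)\Ex{\sigma_x\sigma_y\sigma_v\sigma_w}$ and $\mu[v\leftrightarrow w,\,v\notin\C]=\mu[Y^2]$. Subtracting, we find
$\mu[v,w\in\C]=G(v,w)S(v,w)-\mu[(G(v,w)-Y)^2]$.

For (c), condition on the parities of $n_1$ and $n_2$. The open edges are then the odd ones together with an independent percolation of parameters $1-\cosh^{-2}K_e=\tau_e^2$. The claim follows from the Harris inequality.

For (d), a total current $n=n_1+n_2$ with $k(n)$ components has weight $2^{k(n)-|V|}\prod_e(2K_e)^{n_e}/n_e!$, where $V$ is the vertex set. This is at most $2K_{vw}$ times the weight of the current obtained by removing one unit from $vw$. The new current has sources $x\sd y\sd v\sd w$ and connects $x$ to $v$ or to $w$. Now switch.
\end{proof}

We need the Simon--Lieb inequality \cite{Si,Li} in a form where one factor avoids the target vertex.

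\begin{shaded}
\begin{lemma}\label{lem:SL}
If $A$ is a set of vertices and $u\notin A$, then
\[
G_\HH(v,u)\le G_{\HH\sm A}(v,u)+\sum_{y\in A,\,z\notin A}G_{\HH\sm u}(v,y)\,\tau_{yz}\,G_{\HH\sm A}(z,u).
\]
\end{lemma}
\end{shaded}

\begin{proof}
Assume $v\ne u$. Give each edge set $\omega$ the weight $\tau^\omega=\prod_{e\in\omega}\tau_e$, and let $Y_\HH$ be the total weight of the even subgraphs. Then $Y_\HH G_\HH(v,u)$ is the total weight of the sets with $\partial\omega=v\sd u$. For $z\notin A$, the sets with $\partial\omega=z\sd u$ that connect $z$ to $u$ off $A$ have total weight at most $Y_\HH G_{\HH\sm A}(z,u)$. This follows by switching with a second current on $\HH\sm A$, and it holds on every subgraph.

Given $\omega$, walk from $v$ until $u$ is reached. At each step, inspect the uninspected edges at the current vertex in a fixed order, and follow the first one that lies in $\omega$. Walks that avoid $A$ contribute at most $G_{\HH\sm A}(v,u)$. For any other walk, let $\gamma$ be its part up to and including its last step $(y,z)$ out of $A$, and let $\bar\gamma$ be the set of edges inspected along $\gamma$. Given $\gamma$, the contribution is at most
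\[
\tau^\gamma\,\frac{Y_{\HH\sm\bar\gamma}}{Y_\HH}\,G_{\HH\sm A}(z,u)
\le\tau^\gamma\,\frac{Y_{(\HH\sm u)\sm\bar\gamma}}{Y_{\HH\sm u}}\,G_{\HH\sm A}(z,u),
\]
by \eqref{eq:edge} and the Griffiths inequality. Fix $(y,z)$, and let $\omega'$ range over the even subgraphs of $(\HH\sm u)\sm\bar\gamma$. The map $(\gamma,\omega')\mapsto(\gamma\cup\omega')\sm\{yz\}$ is injective, and its images are subgraphs of $\HH\sm u$ with sources $v\sd y$. Summing over $\gamma$ proves the claim.
\end{proof}

\subsection{An inequality of Aizenman--Graham type}

\begin{shaded}
\begin{lemma}\label{lem:AG}
For all vertices $x,v,u$, with the sum running over oriented edges,
\[
\big(G_\HH(x,v)-G_\HH(x,u)G_\HH(u,v)\big)\,G_\HH(v,u)\le\sum_{(y,z)}\tau_{yz}\,G_{\HH\sm u}(v,y)^2\,Q_\HH(x,y;z,u).
\]
\end{lemma}
\end{shaded}

\begin{proof}
By Lemma~\ref{lem:conn}(a), the left side equals $\sum_{\C\not\ni u}w^{xv}_\HH(\C)G_\HH(v,u)$. Apply Lemma~\ref{lem:SL} with $A=\C$. Conditioning on the cluster $\C'$ of $u$ instead of that of $x$, we have
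\[
\sum_{\C\ni y}w_\HH^{xv}(\C)\,G_{\HH\sm\C}(z,u)
=\sum_{\C'}w_\HH^{uz}(\C')\,G_{\HH\sm\C'}(x,y)\,G_{\HH\sm\C'}(y,v)
\le G_{\HH\sm u}(y,v)\,Q_\HH(x,y;z,u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:diff}]
Integrate Lemma~\ref{lem:AG} on $\GG$ over $x$ and $v$. By \eqref{eq:Q}, this gives $\chi^2-\chi B\le B\sum_e\tau_e\,\partial\chi/\partial K_e$. Along the path, $\dd K_e/\dd s$ equals $K_e$ on spatial edges and $1$ on temporal edges, so it is at least $\tau_e$. Hence $X'\le X-1/B$ on $\GG$. Integrate and pass to the limit.
\end{proof}

\section{A priori bounds on the two-point function}\label{s:apriori}

We prove Proposition~\ref{prp:apriori}. For the classical model, the infrared bound gives pointwise decay in every direction, thanks to diagonal reflections. Here no reflection exchanges space and time, and \eqref{eq:mixed} only gives $G_\infty(t,o)\le C/t$. We improve this by a bootstrap.

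\subsection{Bounds on the correlation lengths}

This subsection adapts the reflected currents of \cite{ADTW,DP}. Let $J\le\Jc$. We first note that
\begin{equation}\label{eq:finiteenergy}
1-G(y,z)\ge c\,(\operatorname{dist}(y,z)\wedge1),
\end{equation}
where temporal edges have length $a$. Indeed, by the Griffiths inequality we may fix to $+1$ all spins outside the unit time interval centered at $y$. What remains is a two-state Markov chain with flip rate of order one in a bounded field, for which \eqref{eq:finiteenergy} is clear.

Work in a box with free boundary conditions, which is periodic in time if $\beta<\infty$. Assume it is symmetric under the reflection $\theta$ in a coordinate hyperplane $\Pi$ of vertices, and let $V_-$ be one side of $\Pi$. Fold a single current by adding its restriction to this side to the reflection of its restriction to the other side. Let $S$ be the set of vertices of $V_-$ that are not connected to $\Pi$ in the folded current. Let $\nu^A$ be $Z^{-1}$ times the weight on currents with sources $A$. The switching principle for reflected currents \cite[Section~2.2]{DP}, whose proof applies to all $\theta$-invariant couplings, states that
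\[
\nu^A[y\notin S]=\nu^{A\sd y\sd\theta y}[y\notin S]\qquad(A\subset V_-,\ y\in V_-).
\]
Fix $p\in V_-$, and let $G_S$ be the two-point function of the graph induced on $S$. By this principle, and by conditioning on $S$,
\[
\nu^\vno[y\notin S]=G(y,\theta y),\qquad
D(x):=G(p,x)-G(p,\theta x)=\nu^{p\sd x}[x\in S]=\nu^\vno[G_S(p,x)].
\]
For $z\notin V_-$, apply Lemma~\ref{lem:SL} with $A=S^{\mathrm c}$ and $u=p$ on the event $\{p\in S\}$. This gives
\begin{equation}\label{eq:reflect}
\big(1-G(p,\theta p)\big)G(p,z)\le\sum_{(x,y)}\tau_{xy}\,A_{xy}\,G(y,z),\qquad
A_{xy}=\nu^{p\sd x}[x\in S,\ y\notin S]\le D(x).
\end{equation}
For $y\notin\Pi$, let $A'_{xy}$ be the $\nu^{p\sd x}$-mass of the event that $x$ and $y$ lie in different folded clusters in $S$. Conditioning on the folded cluster of $x$ gives $A_{xy}\le G(y,\theta y)(A_{xy}+A'_{xy})$, and clearly $A_{xy}+A'_{xy}\le D(x)$. Inserting even currents, not both zero, on $xy$ and $\theta(xy)$ gives $A'_{xy}\sinh^2K_{xy}\le D(x)$. Hence
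\[
A_{xy}\le D(x)\,G(y,\theta y)\,\min\Big\{1,\frac1{(1-G(y,\theta y))\sinh^2K_{xy}}\Big\}.
\]
Let $s=\operatorname{dist}(x,\Pi)$. By \eqref{eq:finiteenergy}, all edges, including those with $y\in\Pi$, satisfy
\[
\tau_{xy}A_{xy}\le Ca\,D(x)\,G(y,\theta y)/(s\wedge1).
\]
Moreover, $D(x)\le G(p,x)(1-G(x,\theta x))\le C(s\wedge1)G(p,x)$. So we may let $a\downarrow0$ and then enlarge the box in \eqref{eq:reflect}, by dominated convergence.

First let $\beta=\infty$ and $\Pi=\{t=0\}$. Put $f(t)=G_\infty(t,o)$ and $\phi(t)=\check G_\infty(t,0)$, and let $\Delta\in(0,2]$ be the exponential decay rate of $\phi$. Place $p$ at time $-r$ and sum over all $z$ at time $n$. We obtain
\[
(1-f(2r))\,\phi(n+r)\le C\int_0^\infty\big(\phi(r-s)-\phi(r+s)\big)\,\frac{f(2s)}{s\wedge1}\,\phi(n+s)\,\dd s .
\]
By log-convexity, $\phi(n+s)/\phi(n)\uparrow e^{-\Delta s}$ as $n\uparrow\infty$. Divide by $\phi(n)$, take this limit, and integrate against $r\,\dd r$. Since $\int_0^\infty r(\phi(r-s)-\phi(r+s))\,\dd r=s\chi_\infty$, we find
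\begin{equation}\label{eq:gap}
\Delta^{-2}\le C\chi_\infty\Theta,\qquad\Theta=\int_0^\infty(1+s)f(2s)\,e^{-\Delta s}\,\dd s .
\end{equation}

Now let $\beta\le\infty$ and $\Pi=\{x_1=0\}$. The same computation, with $g$ in place of $\phi$, gives
\[
\xi_\beta^2\le1+C\chi_\beta\sum_{s\ge1}s\,G_\beta(0,(2s-2)e_1)\,e^{-(s-1)/\xi_\beta}.
\]
By (iv), $G_\beta(0,re_1)$ is at most the average of the equal-time correlation over pairs of sites in a cube of side $r/d$. Hence \eqref{eq:mixed} gives, for $r\ge1$,
\[
G_\beta(0,re_1)\le C\int\Big(\frac T{|k|^2}+\frac1{|k|}\Big)\prod_{j=1}^d\Big(1\wedge\frac1{r^2k_j^2}\Big)\dd k\le C\big(Tr^{2-d}+r^{1-d}\big).
\]
This proves \eqref{eq:xi}.

\subsection{Decay in imaginary time}

Fix $J<\Jc$ and $\beta=\infty$. Let $\bar f=\sup_{t>0}t^{d-1}f(t)$, which lies in $[c,\infty)$. We mark quantities at $J'=\Jc-\delta'\le J$ by a prime. Since $\Theta$ increases in $J$, \eqref{eq:gamma} and \eqref{eq:gap} give
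\[
\chi'\le CL/\delta',\qquad\Delta'\ge v\sqrt{\delta'},\qquad\text{where }v=(CL\Theta)^{-1/2}\le1 .
\]
At $J'=0$ the function $f'$ is $e^{-2t}$. The Lebowitz inequality and \eqref{eq:conv} therefore give
\[
f(t)\le e^{-2t}+C\int_\delta^{\Jc}\dd\delta'\int\hat G'(0,k)\,\check G'(t/2,k)\,\dd k .
\]
Split the inner integral at $|k|=\kappa:=M(1+\delta'v^2t^2)/(vt)$, where $M$ is a large constant.

Since $\check G'\ge0$, the region $|k|>\kappa$ contributes at most $C\kappa^{-2}f(t/2)$, and $\int_0^\infty\kappa^{-2}\dd\delta'=M^{-2}$. In the other region, note that $\check G'(\cdot,k)$ is a Laplace transform dominated by $\phi'$, so its measure is supported in $[\Delta',\infty)$. By \eqref{eq:mixed}, $\check G'(t/2,k)\le2t^{-1}e^{-\Delta't/4}\hat G'(0,k)$. Also $\int_{|k|\le\kappa}\hat G'(0,k)^2\,\dd k\le C\kappa^{d-3}\sqrt{\chi'}$ by \eqref{eq:IR}. Integrating over $\delta'$, we obtain
\[
f(t)\le e^{-2t}+CM^{-2}f(t/2)+C_ML^{1/2}v^{2-d}\,t^{1-d}.
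\]
Multiply by $t^{d-1}$ and take the supremum. For large $M$ the middle term is absorbed, and
\begin{equation}\label{eq:boot}
\bar f\le CL^{1/2}(L\Theta)^{(d-2)/2}.
\end{equation}

On the other hand, $f(s)\le\min\{1,C/s,\bar fs^{1-d}\}$. For $d\ge4$ this gives $\Theta\le C\bar f^{1/(d-2)}$, so that $\bar f\le C\bar f^{1/2}$. For $d=3$ it first gives $\Theta\le C/\Delta$, hence $1/\Delta\le C\chi_\infty$ by \eqref{eq:gap}. It then gives $\Theta\le C\bar f\log(2+1/\Delta)\le CL\bar f$, so that $\bar f\le CL^{3/2}\bar f^{1/2}$. In both cases $\bar f\le CL^3$. This completes the proof of Proposition~\ref{prp:apriori}.\qed

\section{Comparison of the temperatures \texorpdfstring{$T$ and $T/2$}{T and T/2}}\label{s:cover}

Let $\tilde\GG$ be the space-time graph with period $2\beta$ and the same $a$, and let $\pi:\tilde\GG\to\GG$ be the projection. We write $\tilde x$ for a lift of $x$, and $z^*$ for the translate of $z\in\tilde\GG$ by time $\beta$. In this section and the next, $\HH$ is any graph obtained from $\GG$ by deleting edges. Let $\tilde\HH=\pi^{-1}\HH$ and $\tilde G_\HH=G_{\tilde\HH}$, and define
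\[
P_\HH(x,y)=\tilde G_\HH(\tilde x,\tilde y)+\tilde G_\HH(\tilde x,\tilde y^*),\qquad
R_\HH=\frac{Z_{\tilde\HH}}{Z_\HH^2},\qquad
W_\HH(A)=\log\frac{R_{\HH\sm A}}{R_\HH}.
\]
The subscript is dropped when $\HH=\GG$. Note that $\int P(o,y)\,\dd y=\chi_{2\beta}$, and that $W$ is additive under successive deletions. On the finite graph, $\eps$ is the maximum of $\tilde G$ over pairs at time distance at least $\beta/2$. Its limit is the quantity in \eqref{eq:eps}.

\subsection{An inequality and an identity}

\begin{shaded}
\begin{lemma}\label{lem:cover}
We have $G_\HH\le P_\HH$. In a field $h\ge0$ we have $\Ex{\sigma_x}_\HH\le\Ex{\sigma_{\tilde x}}_{\tilde\HH}$.
\end{lemma}
\end{shaded}

\begin{proof}
Choose a lift of each vertex, and use the duplicate variables $s_x=\frac12(\sigma_{\tilde x}+\sigma_{\tilde x^*})$ and $t_x=\frac12(\sigma_{\tilde x}-\sigma_{\tilde x^*})$. The Gibbs exponent on $\tilde\HH$ is
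\[
2\sum_{xy}K_{xy}(s_xs_y+\epsilon_{xy}t_xt_y)+2ah\sum_xs_x
\]
with signs $\epsilon_{xy}=\pm1$. The choice $\epsilon\equiv1$ describes two independent copies of $\HH$. Given $S=\{x:s_x\ne0\}$, the fields $s$ on $S$ and $t$ on $S^{\mathrm c}$ are independent Ising models. Thus $S$ has weight $Z^h(S)Z^\epsilon(S^{\mathrm c})$, the product of their partition functions.

For $\epsilon\equiv1$, this weight satisfies the FKG lattice condition by \eqref{eq:super}. By Ginibre's inequality $|\Ex{t_xt_y}^\epsilon|\le\Ex{t_xt_y}^1$, the ratio $Z^\epsilon/Z^1$ decreases in every coupling. So $Z^\epsilon(S^{\mathrm c})/Z^1(S^{\mathrm c})$ increases in $S$, and the signs make $S$ stochastically larger. The conditional means of $s_x$ and $s_xs_y$ increase in $S$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:cover}]
In a finite box $\Lambda$, Lemma~\ref{lem:cover} gives $G_\beta(t,x)\le G_{2\beta}(t,x)+G_{2\beta}(t+\beta,x)$ for every $\beta>0$. Iterate this inequality. The ground state of $H_\Lambda$ is unique and invariant under the global spin flip, so $G_{2^n\beta}$ decays exponentially in the time distance, uniformly in $n$. We may therefore let $n\uparrow\infty$, and then $\Lambda\uparrow\Z^d$ by monotone convergence.
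\end{proof}

The following identity is the starting point of the lower bound on the thermal mass.

\begin{shaded}
\begin{lemma}\label{lem:identity}
We have $R_\HH\le1$ and
\begin{equation}\label{eq:identity}
P_\HH(x,y)=\sum_\C w_\HH^{xy}(\C)\,e^{W_\HH(\C)}.
\end{equation}
\end{lemma}
\end{shaded}

\begin{proof}
Project a current on a double cover to a current $n$ on $\HH$, viewed as a multigraph. The total weight above $n$ is $\prod_eK_e^{n_e}/n_e!$ times the number of ways to lift the edges of $n$ with the prescribed sources. This number factorizes over the components of $n$.

Consider a component with vertex set $V$ and $k$ edges. Changing the lift of an edge $uv$ changes the source set by $\pi^{-1}\{u,v\}$. So the source sets that occur form one coset of $\{\pi^{-1}A:A\subset V,\ |A|\text{ even}\}$, and each occurs $2^{k-|V|+1}$ times. The source sets that project mod 2 to $\partial n\cap V$ form a coset of the twice larger group $\{\pi^{-1}A:A\subset V\}$.

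For the trivial cover, the empty source set occurs above every sourceless component. Hence $R_\HH\le1$, a special case of \cite{Ru}. If the component contains $x$ and has sources $x\sd y$, then exactly one of $\tilde x\sd\tilde y$ and $\tilde x\sd\tilde y^*$ occurs, because they differ by $\pi^{-1}\{y\}$. After summing over the lift of $y$, this component therefore has the same weight for $\tilde\HH$ as for the trivial cover. Summing over the remaining edges gives
$Z_{\tilde\HH}P_\HH(x,y)=\sum_\C\iota(\C)Z_{\tilde\HH\sm\pi^{-1}\C}$. Comparison with \eqref{eq:weight} proves \eqref{eq:identity}.
\end{proof}

We next bound $W$. Let $e=xu$ be an edge with lift $\tilde e=\tilde x\tilde u$. With all correlations computed after deleting $e$ and its lifts,
\[
e^{W_\HH(e)}=\frac{\big(1+\tau_eG_{\HH\sm e}(x,u)\big)^2}{\big(1+\tau_e\tilde G_{\HH\sm e}(\tilde x,\tilde u)\big)^2+\tau_e^2\Ex{\sigma_{\tilde e};\sigma_{\tilde e^*}}}.
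\]
The covariance lies in $[0,2\eps^2]$, and $G_{\HH\sm e}(x,u)\le\tilde G_{\HH\sm e}(\tilde x,\tilde u)+\eps$ by Lemma~\ref{lem:cover}. Thus
\begin{equation}\label{eq:Wedge}
-2\tau_e\eta\le W_\HH(e)\le2\tau_e\eps,\qquad
\eta:=\eps^2+\max_{\HH}\ \max_{\tilde x\tilde u\text{ edge of }\tilde\GG}\big(\tilde G_\HH(\tilde x,\tilde u)-G_\HH(x,u)\big)^+ .
\end{equation}
For a vertex set $A$, let $\tau(\partial A)$ be the sum of $\tau_e$ over the edges of $\HH$ that leave $A$, and let $\|A\|=a|A|+\tau(\partial A)$. Then
\begin{equation}\label{eq:Wset}
-2\eta\,\tau(\partial A)\le W_\HH(A)\le C\eps\|A\|.
\end{equation}
For the lower bound, first delete the edges that leave $A$. Then $R$ factorizes, and deleting the interior of $A$ can only increase it, since $R\le1$. For the upper bound, delete also the spatial edges inside $A$ and one edge of each full time circle in $A$. What is left of $A$ is a union of paths, on which $R=1$.

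\subsection{Upper bound on the thermal mass}

\begin{shaded}
\begin{lemma}\label{lem:transfer}
Let $\Jc/2\le J\le\Jc$, and let $\Phi$ be a function of vertex sets with values in $[0,1]$. Then
\[
\sum_\C w_\HH^{xy}(\C)\,\Phi(\C)\ge\sum_{\tilde y\in\pi^{-1}y}\sum_{\tilde\C}w_{\tilde\HH}^{\tilde x\tilde y}(\tilde\C)\,\Phi(\pi\tilde\C)-C\eps\,(P*P)(x,y).
\]
In particular,
\begin{equation}\label{eq:PG}
G_\HH(x,y)\ge P_\HH(x,y)-C\eps\,(P*P)(x,y).
\end{equation}
\end{lemma}
\end{shaded}

Integrating \eqref{eq:PG} over $y$ with $\HH=\GG$ proves Proposition~\ref{prp:upper}.

\begin{proof}
On the clusters of $\tilde x$ with $\tilde\C\cap\tilde\C^*=\vno$, the projection is injective and preserves $\iota$. For such a cluster let $\C=\pi\tilde\C$. By \eqref{eq:super} and \eqref{eq:Wset},
\[
\Big(\frac{Z_{\HH\sm\C}}{Z_\HH}\Big)^2=e^{-W_\HH(\C)}\,\frac{Z_{\tilde\HH\sm(\tilde\C\cup\tilde\C^*)}}{Z_{\tilde\HH}}
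\ge\big(1-C\eps\|\tilde\C\|\big)\Big(\frac{Z_{\tilde\HH\sm\tilde\C}}{Z_{\tilde\HH}}\Big)^2 .
\]
By Lemma~\ref{lem:conn}(a),(c) and \eqref{eq:tau}, the weighted sum of $\|\tilde\C\|$ over $\tilde y$ and $\tilde\C$ is at most $C(P*P)(x,y)$.

It remains to bound the weight of the clusters that meet their translate. Let $z^+$ be the successor of $z$ in time. Follow the time direction from a point of $\tilde\C\cap\tilde\C^*$. Either this set contains a whole time circle, or there is a $z$ such that $z,z^*\in\tilde\C$ and the edge $zz^+$ is closed or absent from $\tilde\HH$. By Lemma~\ref{lem:conn}(b),(c), the weight in question is at most
\begin{equation}\label{eq:selfint}
C\sum_{z\in\tilde\GG}\big(a+\ind{zz^+\notin\tilde\HH}\big)\,\tilde G_\HH(z,z^*)\,\tilde G(\tilde x,z)\,P(\pi z,y).
\end{equation}
The terms with the factor $a$ sum to at most $C\eps(P*P)(x,y)$.

If $zz^+\notin\tilde\HH$, let $Y_z$ be the set of vertices within time distance $1$ of $z$ that are joined to $z$ by temporal edges of $\tilde\HH$. We claim that $\tilde G_\HH(z,z^*)\le C\eps\,a|Y_z|$. This is clear if $a|Y_z|\ge\frac12$. Otherwise only spatial edges leave $Y_z$, and the claim follows from Lemma~\ref{lem:SL} with $A=Y_z$. The sets $Y_z$ are disjoint. By \eqref{eq:harnack}, the remaining terms of \eqref{eq:selfint} therefore also sum to at most $C\eps(P*P)(x,y)$.
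\end{proof}

\section{Lower bound on the thermal mass for \texorpdfstring{$d\ge4$}{d>3}}\label{s:lower}

In this section $d\ge4$, $\beta$ is large and $T^d\le\delta\le T^{d-1}$. Thus $\eps\le CT^{d-1}$ and $\chi_{2\beta}\le C\beta^d$. We show in turn that $W$ is almost monotone, that deleting a time interval increases it by order $T^{d-1}$, and that these gains add up along a cluster.

\subsection{Approximate monotonicity}

\begin{shaded}
\begin{lemma}\label{lem:sign}
We have $\limsup_{\Lambda\uparrow\Z^d}\limsup_{a\downarrow0}\eta=o(T^{d-1})$ as $\beta\uparrow\infty$, uniformly in $\delta$.
\end{lemma}
\end{shaded}

\begin{proof}
Fix $\HH$, an edge $\tilde x\tilde u$ of $\tilde\GG$, and a small constant $\delta_1>0$. Let the spatial coupling be $J'=\Jc-\delta'$, with $\delta\le\delta'\le\delta_1$, and put $\varphi(J')=\tilde G_\HH(\tilde x,\tilde u)-G_\HH(x,u)$. At $\delta'=\delta_1$, \eqref{eq:PG} gives $\varphi\le C\eps\chi_{2\beta}$. In the limit this is exponentially small in $\beta$, by Proposition~\ref{prp:cover} and exponential decay in the ground state. By \eqref{eq:Q},
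\begin{equation}\label{eq:phi}
\frac{\dd\varphi}{\dd J'}=a\sum_{(v,w)}\Big(\sum_{(\tilde v,\tilde w)}Q_{\tilde\HH}(\tilde x,\tilde v;\tilde u,\tilde w)-Q_\HH(x,v;u,w)\Big),
\end{equation}
where $(v,w)$ runs over the oriented spatial edges of $\HH$, and $(\tilde v,\tilde w)$ over its two lifts. We bound this by the diagrams
\[
\nabla=(P*P*P)(o,o),\qquad b=(\tilde G*\tilde G)(z,z^*),
\]
evaluated at $J'$. We use \eqref{eq:harnack} freely to move arguments to neighbors.

Apply Lemma~\ref{lem:transfer} with $\Phi(\C)=G_{\HH\sm\C}(u,w)/P(u,w)$, and then \eqref{eq:PG} on $\HH\sm\pi\tilde\C$. This gives
\begin{align*}
Q_\HH(x,v;u,w)\ge{}&\sum_{(\tilde v,\tilde w)}\sum_{\tilde\C}w_{\tilde\HH}^{\tilde x\tilde v}(\tilde\C)\,G_{\tilde\HH\sm(\tilde\C\cup\tilde\C^*)}(\tilde u,\tilde w)\\
&-C\eps\big((P*P)(x,v)\,P(u,w)+P(x,v)\,(P*P)(u,w)\big).
\end{align*}
The second line contributes at most $C\eps\nabla$ to \eqref{eq:phi}. The first line differs from $\sum Q_{\tilde\HH}$ only through the deletion of $\tilde\C^*$, whose effect we now estimate.

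The clusters with $\tilde u\in\tilde\C^*$ lose at most $\tilde G(\tilde x,\tilde u^*)\tilde G(\tilde u^*,\tilde v)\tilde G(\tilde u,\tilde w)$ in total, by Lemma~\ref{lem:conn}(a). This contributes at most $C\eps b$. For the other clusters, apply Lemma~\ref{lem:SL} on $\tilde\HH\sm\tilde\C$ with $A=\tilde\C^*$. By Lemma~\ref{lem:conn}(a),(c) and \eqref{eq:tau}, they lose at most
\[
C\int\tilde G(\tilde x,z^*)\,\tilde G(z^*,\tilde v)\,\tilde G(\tilde w,z)\,\tilde G(z,\tilde u)\,\dd z .
\]
Integrating over $\tilde v$ and then over $z$, we see that this contributes at most $Cb^2$. Thus, uniformly in $\HH$,
\[
\dd\varphi/\dd J'\le C(\eps\nabla+b^2+\eps^2).
\]

We now evaluate the diagrams in the limit. By \eqref{eq:conv}, the Schwarz inequality and \eqref{eq:mixed},
\[
b^2\le4\int\check G_{2\beta}(\beta/2,k)\,\dd k\int\hat G_{2\beta}(0,k)^2\,\check G_{2\beta}(\beta/2,k)\,\dd k
\le4\eps T\int\hat G_{2\beta}(0,k)^3\,\dd k\le4\eps\nabla .
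\]
Since $d\ge4$ and $\chi_{2\beta}\le C/\delta'$, the infrared bound gives
\[
\nabla=T\sum_{\omega\in2\pi T\Z}\int\hat G_{2\beta}(\omega,k)^3\,\dd k\le CT\sum_{\omega\in2\pi T\Z}\frac1{\omega^2+\delta'}\le C\Big(\frac T{\delta'}+\frac1{\sqrt{\delta'}}\Big).
\]
Integrating over $\delta'\in[\delta,\delta_1]$, we find that the $\limsup$ in the lemma is at most
$o(T^{d-1})+CT^{d-1}(T\log\beta+\sqrt{\delta_1})$. Since $\delta_1$ is arbitrary, the proof is complete.
\end{proof}

\subsection{The gain from a time interval}

\begin{shaded}
\begin{lemma}\label{lem:interval}
Let $1\le\ell\le\beta/4$. Let $I$ be a time interval of length at most $2\ell$ with endpoints $x,u$, all of whose temporal edges belong to $\HH$. Let $\tilde x,\tilde u$ be the endpoints of one of its lifts. Then
\[
W_\HH(I)\ge c_\ell\Big(\tilde G_\HH(\tilde x,\tilde u^*)-C\eps\,(P*P)(x,u)\Big)-C_\ell\,\eta,
\]
where $C$ does not depend on $\ell$.
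\end{lemma}
\end{shaded}

\begin{proof}
The idea is to write $\sigma_x\sigma_u$ as a linear combination of edge deletions. For a set $F$ of temporal edges of $I$, let $U_F=\prod_{e\in F}e^{K(1-\sigma_e)}$. Since $e^{2K}=1/a$, we have $\sigma_e=1+\alpha-\alpha U_e$ with $\alpha=2a/(1-a)$. If $I$ has $n\le2\ell/a$ edges, then
\begin{equation}\label{eq:expand}
\sigma_x\sigma_u=\sum_F(1+\alpha)^{n-|F|}(-\alpha)^{|F|}\,U_F,
\end{equation}
and the same holds on the lift of $I$.

By \eqref{eq:edge}, $\Ex{U_F}_\HH=e^{K|F|}Z_{\HH\sm F}/Z_\HH\le2^{|F|}$, and likewise $\Ex{U_{\tilde F}}_{\tilde\HH}\le2^{|F|}$. Moreover,
\[
\Ex{U_{\tilde F}U_{\tilde F^*}}_{\tilde\HH}=e^{W_\HH(F)}\Ex{U_F}_\HH^2,\qquad
0\le\log\frac{\Ex{U_{\tilde F}U_{\tilde F^*}}_{\tilde\HH}}{\Ex{U_{\tilde F}}_{\tilde\HH}^2}\le2|F|^2\eps^2 .
\]
The first relation is the definition of $W$. For the second, delete the edges of $\tilde F$ one at a time using \eqref{eq:edge}, and note that deleting an edge of $\tilde F^*$ lowers the correlation on an edge of $\tilde F$ by at most $2\eps^2$.

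Since $\tau(\partial I)\le C\ell$, \eqref{eq:Wset} shows that $W^+:=W_\HH(I)+C\ell\eta$ is nonnegative. By \eqref{eq:Wedge} and \eqref{eq:Wset},
\[
-2|F|\eta\le W_\HH(F)=W_\HH(I)-W_{\HH\sm F}(I)\le W^+ .
\]
Hence $|\Ex{U_F}_\HH-\Ex{U_{\tilde F}}_{\tilde\HH}|\le2^{|F|}(W^++2|F|^2\eta)$. Since $n\alpha\le C\ell$, \eqref{eq:expand} gives
\[
G_\HH(x,u)-\tilde G_\HH(\tilde x,\tilde u)\le C_\ell(W^++\eta).
\]
By \eqref{eq:PG}, the left side is at least $\tilde G_\HH(\tilde x,\tilde u^*)-C\eps(P*P)(x,u)$.
\end{proof}

The next lemma shows that, for $\HH=\GG$ and a long interval, the first term in the bracket dominates.

\begin{shaded}
\begin{lemma}\label{lem:bulk}
In the limit $a\downarrow0$, $\Lambda\uparrow\Z^d$, we have $G_{2\beta}(t,o)\ge cT^{d-1}$ for all $t$. If $x,u$ lie on the same time line at distance at least $\ell$, then $(P*P)(x,u)\le C(\ell^{-1/2}+T\log\beta)$.
\end{lemma}
\end{shaded}

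\begin{proof}
For the first claim we may, by monotonicity, take $t=\beta$ and increase $\delta$ to $T^2/M$, where $M$ is a large constant. By \eqref{eq:chilower} and \eqref{eq:eps}, $\chi_{2\beta}\ge cM\beta^2$ and $\xi_{2\beta}^2\le CM\beta^2$ for large $\beta$. If $|k|\le cT/\sqrt M$, then \eqref{eq:IR} and \eqref{eq:tail} give
\[
\check G_{2\beta}(\beta,k)\ge\frac1{2\beta}\Big(\hat G_{2\beta}(0,k)-\sum_{\omega\in\pi T\Z\sm\{0\}}\frac C{\omega^2}\Big)\ge(cM-C)\beta\ge\beta .
\]
Since $\check G_{2\beta}\ge0$ everywhere, integration over $k$ proves the claim.

For the second claim, \eqref{eq:conv} gives $(P*P)(x,u)\le4\int\hat G_{2\beta}(0,k)\,\check G_{2\beta}(\ell/2,k)\,\dd k$. The two bounds in \eqref{eq:mixed} imply
\[
\check G_{2\beta}(\ell/2,k)\le T\hat G_{2\beta}(0,k)+C\ell^{-1/2}|k|^{-3/2}.
\]
It remains to note that $\int|k|^{-7/2}\dd k<\infty$ and $\int\hat G_{2\beta}(0,k)^2\dd k\le C\log\beta$ for $d\ge4$.
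\end{proof}

\subsection{Proof of Proposition~\ref{prp:lower}}

Choose $(y,\C)$ at random with probability $a\,w^{oy}(\C)/\chi_\beta$, and write $\mathbb P,\mathbb E$ for its law and mean. By Lemma~\ref{lem:identity} and Jensen's inequality,
\begin{equation}\label{eq:jensen}
\chi_{2\beta}/\chi_\beta=\mathbb E\big[e^{W(\C)}\big]\ge\exp\mathbb E[W(\C)].
\end{equation}
Lemma~\ref{lem:conn} and \eqref{eq:tau} give
\begin{equation}\label{eq:moments}
\mathbb P[v\in\C]=G(o,v),\qquad
\mathbb P[v,w\in\C]\le G(v,w)\big(G(o,v)+G(o,w)\big),\qquad
\mathbb E[\tau(\partial\C)]\le C\chi_\beta .
\end{equation}

Fix a large constant $\ell$, and take $N$ divisible by $\lfloor\beta/\ell\rfloor$. Partition each time circle into $\lfloor\beta/\ell\rfloor$ equal intervals. Call all these intervals $I_i$, and their endpoints $x_i,u_i$. By Lemma~\ref{lem:bulk}, if first $\ell$ and then $\beta$ are large,
\begin{equation}\label{eq:gain}
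\tilde G(\tilde x_i,\tilde u_i^*)-C\eps(P*P)(x_i,u_i)\ge cT^{d-1}.
\end{equation}
Let $\mathcal I=\{i:I_i\subset\C\}$. By Lemma~\ref{lem:conn}(c), $c_\ell G(o,x_i)\le\mathbb P[i\in\mathcal I]\le G(o,x_i)$. Hence \eqref{eq:harnack}, \eqref{eq:moments} and $G\le P$ give
\begin{equation}\label{eq:count}
c_\ell\chi_\beta\le\mathbb E|\mathcal I|\le C_\ell\chi_\beta,\qquad
\mathbb E\sum_{i,j\in\mathcal I}P(x_i,x_j)\le C_\ell\chi_\beta\,(P*P)(o,o)\le C_\ell\chi_\beta .
\end{equation}
In the last step we used $(P*P)(o,o)\le2B_{2\beta}$ and \eqref{eq:bubble}.

Select each $i\in\mathcal I$ independently with probability $p$. Delete the selected intervals one at a time, and then the rest of $\C$. Let $\HH$ be the graph just before $I_i$ is deleted. Every vertex of $\tilde\GG$ is at time distance at least $\beta/2$ from $\tilde x_i$ or from $\tilde x_i^*$. So Lemma~\ref{lem:SL} and \eqref{eq:harnack} give
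\[
\tilde G_\HH(\tilde x_i,\tilde u_i^*)\ge\tilde G(\tilde x_i,\tilde u_i^*)-C_\ell\,\eps\sum_{j\ne i\text{ selected}}P(x_i,x_j).
\]
Use Lemma~\ref{lem:interval} and \eqref{eq:gain} for each selected interval, and \eqref{eq:Wset} for the final deletion. Averaging over the selection, we obtain
\[
W(\C)\ge p\,\big(c_\ell T^{d-1}-C_\ell\eta\big)\,|\mathcal I|-C_\ell\,p^2\eps\sum_{i,j\in\mathcal I}P(x_i,x_j)-2\eta\,\tau(\partial\C).
\]
By \eqref{eq:moments} and \eqref{eq:count},
\[
\mathbb E[W(\C)]\ge\big((c_\ell\,p-C_\ell\,p^2)\,T^{d-1}-C_\ell\,\eta\big)\chi_\beta .
\]
Fix $p$ small. By Lemma~\ref{lem:sign}, the right side is at least $cT^{d-1}\chi_\beta$ for large $\beta$. Together with \eqref{eq:jensen}, this proves the proposition.\qed

\section{Lower bound on the thermal mass for \texorpdfstring{$d=3$}{d=3}}\label{s:three}

For $d=3$ the diagrams in Lemma~\ref{lem:sign} are too large, and we use the second part of Lemma~\ref{lem:cover} instead. If $\chi_\beta$ were much larger than $\beta^2$, the magnetization at temperature $T$ would stay linear in $h$ beyond the field at which the ground-state magnetization saturates.

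\subsection{Saturation of the magnetization}

On $\GG$ with field $h$, let $m=\Ex{\sigma_o\sigma_\gh}$ and $m'=\partial m/\partial h$. The symbols $G,\chi,B$ refer to $h=0$. The following is a continuous-time version of an inequality of Aizenman and Fern\'andez \cite{AF}, and the proof uses their idea of dilution.

\begin{shaded}
\begin{lemma}\label{lem:AF}
Let $\Jc/2\le J\le\Jc$ and $0<\rho\le1$. If $m'\ge\rho\chi\ge2B$, then $-m''\ge c\rho^7h\chi^4/B^3$.
\end{lemma}
\end{shaded}

\begin{proof}
By Lemma~\ref{lem:conn}(a), $m'=\int\dd y\sum_{\C\not\ni\gh}w^{oy}(\C)$. Differentiating \eqref{eq:weight} gives
\begin{equation}\label{eq:m2}
-m''=2\int\dd y\sum_{\C\not\ni\gh}w^{oy}(\C)\,\Gamma(\C),\qquad
\Gamma(\C)=\int\big(m-G_{\GG\sm\C}(x,\gh)\big)\,\dd x .
\end{equation}
Recall that the weight of a cluster that avoids $\gh$ is at most its weight at $h=0$.

\emph{Step 1: the effect of one edge.} Let $\lambda$ be the maximum of $\int\Ex{\sigma_x\sigma_\gh;\sigma_e}_{\GG\sm e}\,\dd x$ over the edges $e$ that do not contain $\gh$. Differentiating \eqref{eq:edge} in $K_e$ shows that $\int\Ex{\sigma_x\sigma_\gh;\sigma_e}_{\GG}\,\dd x\le(1-\tau_e^2)\lambda$. Integrate Lemma~\ref{lem:AG} over $x$, with $u=\gh$. By \eqref{eq:tau} and \eqref{eq:Q},
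\[
mm'\le CB\lambda+hBm',
\]
where the last term comes from $z=\gh$. By the GHS inequality, $m\ge hm'\ge2hB$. Hence $\lambda\ge cmm'/B$. By translation invariance, the maximum is attained on all edges of one direction. Let $e(v)$ be the edge that leaves $v$ in this direction, and let $\tau=\tau_{e(v)}$.

\emph{Step 2: stability.} Let $A$ be a set of vertices with $v\notin A$, let $F=\{e(w):w\in A\}$, and let $\HH=\GG\sm e(v)$. We claim that
\begin{equation}\label{eq:stable}
\int\Ex{\sigma_x\sigma_\gh;\sigma_{e(v)}}_{\HH\sm F}\,\dd x\ge\lambda-Cm\chi\tau\sum_{w\in A}G(v,w).
\end{equation}
Let $(y,z)$ be an orientation of $e(v)$, and consider $Q_\HH(x,y;z,\gh)=\sum_{\C\not\ni\gh}w^{xy}_\HH(\C)G_{\HH\sm\C}(z,\gh)$. Deleting $F$ removes the clusters that use an edge of $F$. Their total weight is at most $C\tau\sum_{w\in A}G(x,w)G(w,y)$, by Lemma~\ref{lem:conn}(a) for temporal edges, and by Lemma~\ref{lem:conn}(d) and \eqref{eq:harnack} for spatial edges. Each of them carried a factor of at most $m$. The other clusters can only gain weight. For them, $G_{\HH\sm\C}(z,\gh)$ decreases by at most $Cm\tau\sum_{w\in A}G(z,w)$, by \eqref{eq:edge} and \eqref{eq:Q}. Integration over $x$ proves \eqref{eq:stable}.

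\emph{Step 3: dilution.} Let $0<p\le c$, and select each $v\in\C$ independently with probability $pa/\tau\le1$. Deleting the selected edges $e(v)$ lowers the magnetization by no more than deleting $\C$ does. Delete them one at a time, use \eqref{eq:edge} and \eqref{eq:stable}, and average. This gives
\[
\Gamma(\C)\ge\tfrac12p\lambda\,a|\C|-Cp^2m\chi\,a^2\sum_{v,w\in\C}G(v,w).
\]
By conditioning on $\C(\gh)$, Lemma~\ref{lem:conn}(a), translation invariance and the Schwarz inequality,
\[
\int\dd y\sum_{\C\not\ni\gh}w^{oy}(\C)\,a|\C|=\mu^{\vno,\vno}\Big[\Big(\int G_{\GG\sm\C(\gh)}(o,y)\,\dd y\Big)^2\Big]\ge(m')^2 .
\]
By Lemma~\ref{lem:conn}(b) at $h=0$, the corresponding sum of $a^2\sum_{v,w\in\C}G(v,w)$ is at most $2\chi^2B$. So \eqref{eq:m2} yields
\[
-m''\ge m\chi^3\big(cp\rho^3/B-Cp^2B\big).
\]
Take $p$ to be a small multiple of $\rho^3/B^2$, which is allowed since $B\ge c$, and use $m\ge\rho\chi h$.
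\end{proof}

\subsection{Proof of Proposition~\ref{prp:three}}

Assume that $\chi_\beta\ge1/(7\delta)$. By \eqref{eq:bubble}, we can choose $\beta_1=2^n\beta$ so large that $B_{\beta_1}\le CL$. Write $\chi=\chi_{\beta_1}$, so that $\chi_\beta\le\chi\le CL/\delta$. Put $\rho=\chi_\beta/(8\chi)\ge c/L$. Then $\rho\chi\ge2B_{\beta_1}$ for small $\delta$.

At the inverse temperature $\beta_1$, the function $m'$ starts at $\chi$ and decreases in $h$, by the GHS inequality. Integrating Lemma~\ref{lem:AF} shows that $m'<\rho\chi$ for $h\ge h_0:=CL^5\chi^{-3/2}$. By Lemma~\ref{lem:cover},
\begin{equation}\label{eq:mupper}
m_\beta(h)\le m_{\beta_1}(h)\le\chi h_0+\rho\chi h\le CL^5\chi_\beta^{-1/2}+\tfrac18\chi_\beta h .
\end{equation}

At the inverse temperature $\beta$, let $\Sigma$ be the integral of the spin over the product of the time circle and a cube of side $C(1+\xi_\beta)$. By \eqref{eq:eps}, this region has volume $V\le C\beta L^3\delta^{-3/2}$. By \eqref{eq:tail}, $\frac12V\chi_\beta\le\Ex{\Sigma^2}\le V\chi_\beta$ at zero field. Switch off the field outside the region. The Griffiths and GHS inequalities and spin-flip symmetry give
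\[
Vm_\beta(h)\ge\frac{\Ex{\Sigma e^{h\Sigma}}}{\Ex{e^{h\Sigma}}}\ge h\Ex{\Sigma^2}\,e^{-h^2\Ex{\Sigma^2}/2}.
\]
For $h=(V\chi_\beta)^{-1/2}$ we obtain $m_\beta(h)\ge\frac14\chi_\beta h$. Comparison with \eqref{eq:mupper} yields
\[
(7\delta)^{-2}\le\chi_\beta^2\le CL^{10}V\le C\beta L^{13}\delta^{-3/2},
\]
that is, $\delta\ge cT^2L^{-26}$.\qed

\end{document}
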